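\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Sym}{Sym}

\title{The least genus of a subvariety of a generic hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least geometric genus of a curve on a generic hypersurface of degree $d$ in $\PP^{n+1}$, $n\ge3$. When there are no lines, that is when $d\ge 2n$, it equals $\binom{d-1}2-3(n-1)$ and is attained only by plane sections. For the sextic threefold it is $4$. We also bound twists of the canonical bundle of subvarieties of higher dimension, and deduce that for $d\ge 2n+5$ linear sections minimize the geometric genus in every codimension at least $2$.
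\end{abstract}

\maketitle

Lower bounds for the genus of a subvariety of a generic hypersurface $X\subset\PP^{n+1}$ of degree $d$ go back to Clemens \cite{C} and Ein \cite{E}. Voisin \cite{V} sharpened them, and showed that for $n\ge3$ there are no rational curves on $X$ once $d\ge2n$. For $n=2$ and $d\ge5$, Xu \cite{X} found the least genus of a curve on $X$, namely $\binom{d-1}2-3$. Ran \cite{R} considered a desingularized subvariety $Y$ of codimension $2$ spanning a $\PP^{p+1}$. He showed that, up to two alternatives, $h^0(K_Y(n+3-d))\ge\min(p,3)$, and deduced that a curve on the generic sextic threefold has genus at least $2$, and at least $3$ if it is nondegenerate. Clemens and Ran \cite{CR} extended this to arbitrary codimension. Subsequent work \cite{P,CoR,Ye,LZ} has been directed at hyperbolicity, that is, at inequalities $2g-2\ge\varepsilon\deg Y$. The last case, the sextic threefold, was settled by Lou and Zhao \cite{LZ} with a constant $\varepsilon$ that is not explicit. Ciliberto and Zaidenberg \cite{CZ} ask for the least genus of a curve on $X$ as a function of $n$ and $d$.

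In this paper we answer that question, and obtain a similar result for subvarieties of higher dimension. We work over $\mathbb C$. We call $X$ \emph{generic} if the coefficients of its equation $F$ are algebraically independent over $\QQ$; this holds outside a countable union of hypersurfaces in the space of forms.

\begin{theorem}\label{T1}
Let $X\subset\PP^{n+1}$ be generic of degree $d\ge2n$, with $n\ge3$. Then every irreducible curve on $X$ has geometric genus at least
\[
g_0=\binom{d-1}{2}-3(n-1).
\]
There are curves of genus $g_0$ on $X$, and all of them are plane sections. In particular, the least genus of a curve on the generic sextic threefold is $4$.
\end{theorem}

To state the second result, let $f:Y\to X$ be a desingularization of an irreducible subvariety of dimension $m$ and codimension $c=n-m$. Put $L=f^*\OO(1)$, let $h_Y$ be the Hilbert function of $f(Y)$, and set
\[
w_j=h^0\bigl(K_Y+(m+2+j-d)L\bigr).
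\]
Thus $w_{d-m-2}=p_g(Y)$. For a smooth section of $X$ by a $\PP^{m+1}$ we have $w_j=\binom{j+m+1}{m+1}$ when $0\le j<d$.

\begin{theorem}\label{T2}
Let $X$ be generic, $m\ge2$, $c\ge2$ and $2c\le j\le d-3$. Then
\begin{equation}\tag{i}
w_j\ \ge\ \frac{j-2c+1}{d-2c+1}\,h_Y(j).
\end{equation}
If $f(Y)$ is not a section of $X$ by a $\PP^{m+1}$, then
\begin{equation}\tag{ii}
w_j>\binom{j+m+1}{m+1}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(a)] $j=d-m-2$ and $d\ge2n+5$;
\item[(b)] $m\ge4c+3$, and either $j=d-m-2$ or $j\le5m$.
\end{enumerate}
\end{theorem}

\begin{remarks}
1. If $d<2n$ then $X$ contains lines. So Theorem~\ref{T1} answers the question of \cite{CZ} for all $n\ge3$ and all $d$.

2. For $j=d-m-2$, (ii) says that the least geometric genus in dimension $m$ is attained only by linear sections. In the setting of \cite{R}, that is $c=2$, and for $n\ge13$, a subvariety other than a linear section satisfies
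\[
p_g(Y)>\binom{d-1}{n-1}\ \ (d\ge n+4),\qquad
h^0(K_Y+(n+4-d)L)>\binom{n+3}{4}\ \ (d\ge7).
\]

3. Unlike Theorem~\ref{T1}, Theorem~\ref{T2} is probably not optimal in its range. We expect (a) to hold for $d\ge2n$, but do not prove this. For $c=2$ the twist considered in \cite{R} is $w_3$, one step below our range; we improve on it only for the sextic threefold.
\end{remarks}

The main new point is in sect.~1. The space of forms of degree $j$ on $Y$ that lift to sections of a twist of the normal bundle contributes to $w_j$, and its codimension is bounded by the dimensions of certain spaces of normal vector fields along a hyperplane section. For curves we bound these spaces by means of slopes (sect.~2); this handles large degree, and a count of parameters handles small degree (sect.~3). In higher dimension these spaces themselves produce sections of the twisted canonical bundle. Both proofs are completed in sect.~4, and some elementary inequalities are checked in the Appendix.

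Several ingredients are borrowed. The generation of the normal bundle by kernel bundles comes from \cite{C,E,V}; see also \cite{CLR}. The passage to the variety of pointed lines comes from \cite{V,CR,P}, and the bound on the degree of an associated scroll from \cite{CoR}. The slope inequality in Proposition~\ref{slope} is close to the bounds of \cite{CR}. The count for plane sections of the sextic is in \cite{R}. Results like Proposition~\ref{low} are due to Wu \cite{W} for threefolds and to Chen and Yang \cite{CY} for $d\gg n$; for $d\gg n$ they can be combined with Ein's inequality to give the lower bound in Theorem~\ref{T1}.

\section{Normal vector fields along a hyperplane section}

Throughout, $X$ is generic of degree $d\ge3$, and $m,c\ge1$. Let $S_t$ be the space of forms of degree $t$ on $\PP=\PP^{n+1}$, let $V=S_1^*$, and let $R_t\subset H^0(Y,L^t)$ be the image of $S_t$. Twists on $Y$ are by $L$. For line bundles, $A\le B$ means that $B-A$ is effective.

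The numbers $w_j$ do not depend on the desingularization, so we may assume that the Gauss map of $f$ is a morphism. Then $f^*T_\PP$ has a locally free quotient $E$ of rank $c+1$ which is generically the normal sheaf of $f$, and
\begin{equation}\label{det}
\det E\le K_Y+(n+2)L .
\end{equation}
The bundle $E(-1)$ is generated by the images $\bar v$ of the vectors $v\in V$. As $X$ is smooth, the derivative of $F$ gives an exact sequence
\[
0\to N\to E\xrightarrow{\ dF\ }L^d\to0 ,
\]
where $N$ has rank $c$. Put $M_t=\ker(S_t\otimes\OO_Y\to L^t)$, and let $J\subset S_{d-1}$ be spanned by the partial derivatives $\partial_vF$. Multiplication $M_1\otimes S_{d-1}\to M_d$ is surjective.

\begin{lemma}\label{lift}
There is a linear map $\psi:S_d\to H^0(E)$ with $dF(\psi(G))=G|_Y$ and $\psi(l\,\partial_vF)=l\bar v$ for $l\in S_1$, $v\in V$. It induces a surjection $M_d\to N$ which kills the image of $M_1\otimes J$.

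If $Y$ is a curve and $\tilde f$ is a lifting of $f$ to the variety $Z$ of pointed lines in $\PP$, let $\tilde E$ be the normal sheaf of $\tilde f$ modulo torsion. Then $\tilde N=\ker(dF:\tilde E\to L^d)$ is also a quotient of $M_d$.
\end{lemma}

\begin{proof}
The data $(F,Y,f)$ are defined over a finitely generated field, so they are the generic member of a family over a $\bar\QQ$-variety. That variety dominates $S_d$, and hence is smooth over $S_d$ at our point. So every first-order deformation of $F$ is followed by one of $(Y,f)$. This gives $\psi$ with the first property.

The partials of $F$ have no linear syzygies, so we may prescribe $\psi$ on $S_1J$ as stated. Then $S_d\otimes\OO_Y\to E$ is surjective, and therefore so is $M_d\to N$. The same argument applies to $\tilde f$, because $GL(V)$ acts transitively on $Z$.
\end{proof}

Since $M_1(1)$ is globally generated, so is $N(1)$.

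Now fix a general $h\in S_1$ and let $Y'\subset Y$ be its divisor. For $i\le 1$ define
\[
U_i=\{\,s|_{Y'}\ :\ s\in H^0(Y,E(i)),\ dF(s)\in hR_{d+i-1}\,\}\subset H^0(Y',N(i)),
\]
and put $u_i=\dim U_i$. We have $S_1U_i\subset U_{i+1}$, and $U_0$ contains $\psi(hP)|_{Y'}$ for all $P\in S_{d-1}$.

\begin{proposition}\label{main}
For $0\le j\le d-2$,
\[
w_j\ \ge\ h^0(E(j-d))\ \ge\ h_Y(j)-(u_0+u_{-1}+\dots+u_{j+1-d}).
\]
\end{proposition}

\begin{proof}
The sections $\bar v$ given by $c$ general vectors are independent outside codimension $2$. They give an exact sequence $0\to\OO_Y^c\to E(-1)\to\det(E(-1))$. Twist by $j+1-d<0$. Then $H^0(E(j-d))$ injects into $H^0((\det E)(j-d-c))$, and \eqref{det} gives the first inequality.

Let $I_t\subset R_t$ consist of the elements of the form $dF(s)$ with $s\in H^0(E(t-d))$. These spaces form an ideal, and $I_d=R_d$ by Lemma~\ref{lift}. Consider multiplication by $h$ from $R_t/I_t$ to $R_{t+1}/I_{t+1}$. An element $P$ of the kernel satisfies $hP=dF(s)$ for some $s\in H^0(E(t+1-d))$. If $s|_{Y'}=0$, then $s$ is divisible by $h$ and so $P\in I_t$. Hence the kernel is a quotient of $U_{t+1-d}$. Summing over $j\le t<d$ bounds $\dim R_j/I_j$, and the second inequality follows.
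\end{proof}

\begin{lemma}\label{rank}
If $c\ge2$, then $U_0$ spans a subspace of dimension at least $2$ in $N_y$ for general $y\in Y'$, and for every $y\in Y'$ if $m=1$.
\end{lemma}

\begin{proof}
The variety of pairs $(y,h)$ with $h(f(y))=0$ is irreducible. So we may fix a general $y\in Y$ and take $h$ general in the fibre $M_{1,y}$. Suppose that all the maps
\[
S_{d-1}\to N_y,\qquad P\mapsto\psi(hP)(y)\qquad(h\in M_{1,y})
\]
have rank at most $1$. A linear space of maps of rank at most $1$ has either a common image or a common kernel. Our maps jointly generate $N_y$, so the latter holds. Thus $\psi(hP)(y)=\beta(P)\alpha(h)$, where $\beta$ is a nonzero functional and $\alpha:M_{1,y}\to N_y$ is surjective.

For $Q\in S_{d-2}$ and $h,h'\in M_{1,y}$ we get $\beta(h'Q)\alpha(h)=\beta(hQ)\alpha(h')$. As $\alpha$ has rank at least $2$, $\beta$ kills every $hQ$. So $\beta$ is a multiple of evaluation at $f(y)$. But $\beta$ kills $J$ by Lemma~\ref{lift}, contradicting the smoothness of $X$.
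\end{proof}

When $m=1$ we write $e=\deg L$ and $\Gamma=Y'$, and $h_\Gamma$ for the Hilbert function of $f(\Gamma)$. Recall that $\Gamma$ is in uniform position \cite[Ch.~3]{H}: any $h_\Gamma(i)$ of its points impose independent conditions on $S_i$.

\begin{lemma}\label{decay}
Let $m=1$, $c\ge2$, $e\ge2$ and $u_0<e$. Then $u_{-i}\le\max(0,u_0-h_\Gamma(i))$ for $i\ge1$.
\end{lemma}

\begin{proof}
By the irreducibility just used, the dimension $\rho$ of the image of $U_{-i}$ in the fibre at $z\in\Gamma$ does not depend on $z$. For the same reason, if $U_0$ had a nonzero element supported at one point, it would have one at each point. This is excluded by $u_0<e$.

Assume $U_{-i}\ne0$, so that $\rho\ge1$. Take $\Gamma_0\subset\Gamma$ with $h_\Gamma(i)-1$ points, and $P\in S_i$ vanishing on $\Gamma_0$ and nowhere else on $\Gamma$. Forms of degree $i$ separate the points of $\Gamma_0$. Hence no nonzero element of $U_{-i}$ is supported on $\Gamma_0$, and $PU_{-i}$ is a subspace of $U_0$ of dimension $u_{-i}$ vanishing on $\Gamma_0$.

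On the other hand, the restriction of $S_iU_{-i}$ to $\Gamma_0$ has dimension $\rho(h_\Gamma(i)-1)$. If $\rho=1$, the restriction of $U_0$ is strictly larger, by Lemma~\ref{rank}. So in all cases $\dim U_0|_{\Gamma_0}\ge h_\Gamma(i)$.
\end{proof}

\section{Slopes of the normal bundle of a curve}

In this section and the next, $n\ge3$, $d\ge2n$, and $Y$ is a curve of genus $g$ and degree $e$ whose image spans a $\PP^r$. There are no lines on $X$, since $d+1>2n=\dim G(1,\PP)$. By \eqref{det},
\begin{equation}\label{degN}
\deg N\le 2g-2-(d-n-2)e .
\end{equation}

Assume $r\ge3$ for the rest of this section. The bundle $M_1$ is the direct sum of a trivial bundle and $M=\ker(R_1\otimes\OO_Y\to L)$. List Harder--Narasimhan slopes with multiplicity: let $\nu_1\ge\dots\ge\nu_r$ be those of $M^*$, and $-\mu_1\le\dots\le-\mu_c$ those of $N$. The $\nu_i$ have sum $e$. They are positive, because $M^*$ is globally generated and $H^0(M)=0$. Put
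\[
\tau=\frac{d-6}4\ \text{ if }d=2n,\qquad \tau=\frac{d-3}4\ \text{ if }d>2n .
\]

\begin{proposition}\label{slope}
At least one of the following holds:
\begin{enumerate}
\item[(A)] $2g-2\ge(d/2-7/3)e$;
\item[(B)] $\nu_1<2e/3$ and $\mu_1\le\max(\nu_2,\,2\nu_1-e)$.
\end{enumerate}
In either case $g\ge2$ and $2g-2\ge\tau e$.
\end{proposition}

\begin{proof}
In case (B) we have $\mu_1<e/2$, so \eqref{degN} gives $2g-2>(d-\frac32(n+1))e\ge\tau e$. The last assertion is thus clear in both cases.

As $N$ is a quotient of $M_1\otimes S_{d-1}$, we have $\mu_1\le\nu_1$. So (B) holds if $\nu_1=\nu_2$. Suppose $\nu_1>\nu_2$. Then $M_1$ has a line bundle quotient $Q$ of degree $-\nu_1$, whose kernel $K$ has slopes $\ge-\nu_2$. The bundle $A=(S_1\otimes\OO_Y)/K$ is an extension of $L$ by $Q$, of degree $\sigma=e-\nu_1\ge\nu_2$. It defines a family of lines through the points $f(y)$, that is, a lifting $\tilde f:Y\to Z$. Let $\alpha\ge\beta\ge0$ be the slopes of $A$. There is an exact sequence
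\begin{equation}\label{filt}
K\otimes S_{d-1}\to M_d\to Q\otimes\Sym^{d-1}A\to0 ,
\end{equation}
and the slopes of its last term are
\[
\lambda_i=-e+(i+1)\alpha+(d-i)\beta,\qquad 0\le i\le d-1 .
\]
Since $X$ contains no lines, $F$ gives a nonzero section of that term. Hence $\lambda_{d-1}\ge0$, that is, $d\alpha+\beta\ge e$.

Suppose first that $\sigma>e/3$. We claim that the slopes of $N$ are at least $\min(-\nu_2,\lambda_1)$. Since $\lambda_1\ge2\sigma-e=e-2\nu_1$, this gives (B). The claim follows from \eqref{filt} if $\alpha=\beta$. Otherwise let $B$ be the line bundle quotient of $A$ of degree $\beta$. The partials of $F$ have no common zero, so $M_1\otimes J\to Q\otimes B^{d-1}$ is surjective. By Lemma~\ref{lift}, the kernel of $M_d\to Q\otimes B^{d-1}$ therefore still maps onto $N$. This kernel has slopes at least $\min(-\nu_2,\lambda_1)$, which proves the claim.

Now suppose that $\sigma\le e/3$. We have $\deg\tilde f^*T_Z=(n+1)\sigma+2e$. So $\tilde N$ has rank $2n-1$ and degree at most $2g-2+(n+1)\sigma-(d-2)e$. It is a quotient of $M_d$, and \eqref{filt} gives
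\[
\deg\tilde N\ge-(2n-1)\sigma-\sum_i(-\sigma-\lambda_i)_+ ,
\]
where $x_+=\max(x,0)$. As $n\le d/2$, we obtain
\[
2g-2\ \ge\ (d-2)e-\tfrac32d\sigma-\sum_i(-\sigma-\lambda_i)_+ .
\]
The right side is a concave function of $(\alpha,\beta)$ on the quadrilateral $\alpha\ge\beta\ge0$, $\alpha+\beta\le e/3$, $d\alpha+\beta\ge e$. At the vertices
\[
\Bigl(\frac e3,0\Bigr),\quad\Bigl(\frac e6,\frac e6\Bigr),\quad\Bigl(\frac e{d+1},\frac e{d+1}\Bigr),\quad\Bigl(\frac ed,0\Bigr)
\]
its values, divided by $e$, are
\[
\frac d2-\frac73,\qquad \frac d2-2,\qquad d-2-\frac{3d}{d+1},\qquad \frac d2-2-\frac1d .
\]
The first is the smallest, so (A) holds.
\end{proof}

\begin{lemma}\label{upper}
Suppose that $d=2n$, $e\ge12$ and {\rm(B)} holds. Put $\Delta=2g-2-\tau e$.
\begin{enumerate}
\item[(i)] If $\Delta\le e/2+c-5$, then $u_0\le c+\Delta$.
\item[(ii)] Let $d=6$ and $g\le4$. If $r=4$, then $u_0\le9$. If $r=3$ and $e\ge14$, then $u_0\le8$, unless $e=14$, $g=4$ and $Y$ is hyperelliptic.
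\end{enumerate}
\end{lemma}

\begin{proof}
First we show $\nu_r>1$. The last Harder--Narasimhan quotient $G$ of $M^*$ is globally generated of positive degree, so $h^0(G)>\operatorname{rk}G$. Hence every $\OO_Y(z)$, $z\in Y$, maps nontrivially to $G$, and $\nu_r\ge1$. If $\nu_r=1$, these pairwise non-isomorphic line bundles would all be Jordan--H\"older factors of $G$, which is absurd.

It follows that $\nu_1+\nu_2\le e-2$, strictly if $r\ge4$. (For $r=3$, either $\nu_3$ is an integer or $\nu_3=\nu_2>e/6$.) So (B) gives
\begin{equation}\label{mu}
\mu_1+\nu_1\le e,\qquad \mu_1\le e/2-1\quad(\text{strictly if }r\ge4).
\end{equation}
By \eqref{degN}, $\sum_j(e/2-\mu_j)\le\Delta$. Hence $\mu_c\ge4$ in case (i), and $\mu_2\ge e/2-5\ge1$ in case (ii). In particular $H^0(N)=0$.

Thus $dF$ is injective on $H^0(E)$, the map $\psi$ factors through $R_d$, and $U_0$ consists of the elements $\psi(hP)|_\Gamma$ with $P\in R_{d-1}$. Such an element is obtained by evaluating at $h$ the map $M\to N$ induced by $l\mapsto\psi(lP)$. Therefore $u_0\le h^0(M^*\otimes N)$.

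The slopes of $M^*\otimes N$ are the $\nu_i-\mu_j$. By \eqref{mu} they are at most $(e/2-\mu_1)+(e/2-\mu_c)\le2g-2$. A semistable bundle of slope $s\in[0,2g-2]$ has at most $(1+s/2)\cdot\text{rank}$ independent sections \cite[Theorem 2.1]{BGN}. So
\[
u_0\le\sum_j\varphi(\mu_j),\qquad \varphi(\mu)=\sum_{\nu_i\ge\mu}\Bigl(1+\frac{\nu_i-\mu}2\Bigr).
\]
Let $\mu$ be one of the $\mu_j$, and let $p$ be the number of terms in $\varphi(\mu)$. If $p\le2$, then $\varphi(\mu)\le e/2+1-\mu$, by \eqref{mu} and $\nu_1+\nu_2\le e-2$. If $p\ge3$, then $\nu_r>1$ gives $\varphi(\mu)\le(e-r)/2+p(3-\mu)/2$. Consequently
\[
u_0\le c+\Delta+\sum_j\chi(\mu_j),
\]
where $\chi(\mu)=0$ for $\mu\ge4$, $\chi(\mu)=(4-\mu)_+/2$ if $r=3$, and $\chi(\mu)=(3-\mu)_+$ if $r=4$. This proves (i).

In case (ii) we have $c+\Delta\le8$, and $\chi(\mu_1)=0$ because $\mu_1\ge(e-6)/2$. If $r=4$, then $\mu_2>1$, so $u_0<10$. If $r=3$, then $\mu_2\ge2$, so $u_0\le9$. Equality forces $g=4$, $e=14$ and $\mu_1=6$. By (B) the $\nu_i$ are then $6,6,2$, so $Y$ has a globally generated line bundle of degree $2$.
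\end{proof}

\section{Counting parameters}

Put $a=r-1$ and $\ell=h^0(L)$. We use the following facts from Castelnuovo theory \cite[Ch.~3]{H}:
\[
h_Y(j)\ge\sum_{i=0}^jh_\Gamma(i),\qquad h_\Gamma(i+i')\ge\min\bigl(e,\,h_\Gamma(i)+h_\Gamma(i')-1\bigr),
\]
and $g\le\sum_{i\ge1}(e-h_\Gamma(i))$. In particular $h_\Gamma(i)\ge\min(e,ai+1)$, and
\begin{equation}\label{cast}
h_Y(d)\ge de+1-\pi,\qquad g\le\pi,\qquad\text{where }\ \pi=\frac{(e-1-a/2)^2}{2a}.
\end{equation}

Let $\mathcal C$ be the closure over $\bar\QQ$ of the point $[f(Y)]$ of the Hilbert scheme. A general member of $\mathcal C$ has the same invariants as $f(Y)$. The hypersurfaces containing a member of $\mathcal C$ are dense in $S_d$, so $h_Y(d)\le\dim\mathcal C$.

On a smooth projective surface, a family of integral curves $C$ of geometric genus $g$ with $-K\cdot C\ge2$ has dimension at most $-K\cdot C+g-1$ \cite[\S3B]{HM}. A member of $\mathcal C$ is specified by its span, its projection to a plane, and $r-2$ further sections of $L$. Hence
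\begin{equation}\label{count}
h_Y(d)\le\dim\mathcal C\le D:=3e+g-1+(a-1)\ell+(a+2)(n-a).
\end{equation}
By Clifford and Riemann--Roch, $\ell\le e/2+1$ if $e\le2g$, and $\ell=e-g+1$ if $e>2g-2$.

\begin{proposition}\label{low}
If $r=2$, then $e=d$ and $g\ge g_0$. If $r\ge3$, then $e\ge2d-4$.
\end{proposition}

\begin{proof}
Let $r=2$. Then $e\le d$ and $h_Y(d)=de+1-\binom{e-1}2$. Since $g\le\binom{e-1}2$, \eqref{count} gives $e(d-e)\le3(n-1)<2(d-2)$. The values $e=1$ and $e=d-1$ would produce a line on $X$, so $e=d$. Now \eqref{count} reads $g\ge g_0$.

For $r\ge3$ and $e\le2d-5$, the inequalities \eqref{cast} and \eqref{count} are incompatible; see part~1 of the Appendix.
\end{proof}

\begin{proposition}\label{list}
Suppose that $r\ge3$ and $g\le g_0$. Then $h_\Gamma(i)\ge3i$ whenever $3i<e$. Moreover $d=2n$, and one of the following holds:
\begin{enumerate}
\item[(i)] $d=6$, $r=4$, $e\ge12$;
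\item[(ii)] $d=6$, $r=3$, $e\ge14$, and $Y$ is not a hyperelliptic curve with $e=14$, $g=4$;
\item[(iii)] $d=8$, $e\ge24$; or $d=10$, $e\ge36$; or $d=12$, $e\ge48$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $e\ge2d-4\ge8$. The first assertion is clear for $r\ge4$, so let $r=3$.

Suppose $\Gamma$ lies on a conic. Laudal's lemma \cite{L} says that an integral space curve of degree $>s(s+1)$, whose general plane section lies on a curve of degree $s$, lies on a surface of degree $s$. So $f(Y)$ lies on a quadric surface, and $e\le2d$. Counting on the minimal resolution of the quadric gives
\[
\dim\mathcal C\le4(n-2)+9+(2e+g-1)\le2e+d^2/2-d+4 .
\]
The lower bound $\sum_{i=0}^d\min(e,2i+1)$ for $h_Y(d)$ is concave in $e$. It exceeds the right side by $d^2/2-d-4>0$ at both $e=2d-4$ and $e=2d$, a contradiction.

So $h_\Gamma(2)=6$. If $h_\Gamma(3)=10$, superadditivity gives $h_\Gamma(i)\ge\min(e,3i)$. Otherwise $\Gamma$ lies on a cubic, which is integral by uniform position. Then B\'ezout gives $h_\Gamma(i)=3i$ for $0<3i<e$, and superadditivity gives $h_\Gamma(i)\ge\min(e,3i-1)$ for the remaining $i$. This proves the first assertion. It also shows that $h_Y(d)\ge H_a(e)$, where
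\[
H_2(e)=\sum_{i=1}^d\min(e,3i),\qquad H_a(e)=\sum_{i=0}^d\min(e,ai+1)\quad(a\ge3),
\]
and that $h_Y(d)\ge H_2(e)+1$ if $r=3$ and $3\nmid e$.

Let $d=6$, so that $2\le g\le4$ and $\ell=e-g+1$. For $r=4$ we have $D\le5e-1$, while for $e=8,\dots,11$ our lower bounds for $h_Y(6)$ are $44,48,52,55$. For $r=3$ we have $D=4e+4$, while for $e=8,\dots,13$ the lower bounds are $42,45,49,52,54,57$. All of these contradict \eqref{count}. Finally let $r=3$, $e=14$, with $Y$ hyperelliptic of genus $4$. Counting the curve, the line bundle, the map to $\PP^3$ and the hyperplane gives $\dim\mathcal C\le7+4+43+4=58$, whereas $h_Y(6)\ge59$.

Let $d\ge7$. In part~2 of the Appendix we check that $H_a(e)>D$ for $2d-4\le e\le e_1$, where $e_1=16$ for $d=7$, $e_1=23$ for $d=8$, and
\[
e_1=\min\Bigl(4d+3,\ \frac{d^2+3d+10}4\Bigr)\qquad\text{for }d\ge9 .
\]
So $e>e_1$. On the other hand, $\tau e\le2g_0-2=d(d-3)-6(n-1)$ gives
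\[
e\le4d-\frac{48}{d-3}\ \text{ if }d>2n,\qquad e\le4d+\frac{24}{d-6}\ \text{ if }d=2n .
\]
These bounds are at most $e_1$ unless $d=2n\in\{8,10,12\}$. In those cases $e>e_1$ is (iii).
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $r\ge3$ and $g\le g_0$, so that we are in one of the cases of Proposition~\ref{list}. In each of them $(d/2-7/3)e>2g_0-2$, so (B) holds and Lemma~\ref{upper} is available. Since $w_{d-3}=g$, Proposition~\ref{main} and Lemma~\ref{decay} give, as soon as $u_0<e$,
\begin{equation}\label{final}
g\ge h^0(E(-3))\ge h_Y(d-3)-u_0-(u_0-h_\Gamma(1))_+-(u_0-h_\Gamma(2))_+ .
\end{equation}

In case (iii) the hypothesis of Lemma~\ref{upper}(i) holds. Using $h_\Gamma(i)\ge3i$ we find
\[
\begin{array}{c|c|c|c|c|c}
d& g_0&\Delta\le& u_0\le& h_Y(d-3)\ge& g\ge\\ \hline
8&12&10&13&46&16\\
10&24&10&14&85&52\\
12&40&6&11&136&112
\end{array}
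\]
and each row contradicts $g\le g_0$. In case (i), \eqref{final} gives $g\ge22-9-5-2=6$, again a contradiction.

In case (ii), \eqref{final} gives $h^0(E(-3))\ge19-8-5-2=4$. Saturating a nonzero section, we get an exact sequence
\[
0\to\OO_Y(Z_0)\to E(-3)\to G(-2)\to0,
\]
with $Z_0$ effective and $G$ a quotient of $V\otimes\OO_Y$ of rank $2$. By \eqref{det}, $\deg Z_0+\deg G\le2g-2\le6$. If $\deg G=0$, the kernel of $V\otimes\OO_Y\to G$ is constant and defines a plane containing $f(Y)$. So $\deg G>0$ and $\deg Z_0\le2g-3$. Line subbundles of $G$ have degree at most $6$, so $G(-2)$ has no sections. By Clifford's theorem $h^0(E(-3))=h^0(Z_0)\le3$, a contradiction.

Thus every curve with $g\le g_0$ is planar. By Proposition~\ref{low} it is a plane section of genus $g_0$.

It remains to show that $X$ has a plane section with exactly $\delta=3(n-1)$ nodes; such a section is integral by Proposition~\ref{low}. Let $\Pi$ be the plane $z_1=\dots=z_{n-1}=0$. We use two classical facts about a nodal plane curve of degree $d$: its nodes impose independent conditions on forms of degree $\ge d-2$, and they can be smoothed independently.

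Take $d$ general lines $l_1,\dots,l_d$ in $\Pi$. Keep the vertices of the triangles $l_{2i-1}l_{2i}l_{2i+1}$, $1\le i\le n-1$, and smooth the other nodes. We get a curve $F_0=0$ with exactly $\delta$ nodes, divided into $n-1$ non-collinear triples. Near $F_0$ the $\delta$-nodal forms make up a smooth variety $\Sigma$, whose tangent space consists of the forms vanishing at the nodes. Choose $G_i$ of degree $d-1$ which is nonzero at the points of the $i$th triple and zero at the other nodes. Consider the map
\[
GL(V)\times\{G\in S_d:\ G|_\Pi\in\Sigma\}\to S_d .
\]
At $(1,F_0+\sum z_iG_i)$, the image of its differential contains all forms vanishing at the nodes, and all $lG_i$ with $l\in S_1$. So the differential is surjective and the map is dominant.
\end{proof}

For Theorem~\ref{T2}, let $m\ge2$. Then $Y'$ is smooth and irreducible of dimension $v=m-1$. We need two facts about a finite-dimensional space $W$ of sections of a vector bundle on $Y'$.

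\begin{lemma}\label{grow}
\textup{(i)} If $\dim W\le\binom{x+v}v$ for an integer $x\ge0$, then $\dim S_1W\ge\theta\dim W$, where $\theta=1+v/(x+1)$. In particular $\dim S_1W>\dim W$ if $W\ne0$.

\textup{(ii)} If $W$ spans a subsheaf of rank $c'\ge1$, the image of $\bigwedge^{c'}W$ in the sections of $\bigwedge^{c'}$ of the bundle has dimension at least $\dim W-c'+1$.
\end{lemma}

\begin{proof}
(i) Choose linear forms $z_0,\dots,z_v$ that are algebraically independent on $Y'$. The graded $\mathbb C[z]$-module generated by $W$ is torsion-free, so it embeds in a free one. Passing to leading terms, we reduce to a set $\mathcal A$ of at most $\binom{x+v}v$ monomials of one degree. By Macaulay's theorem \cite{M}, the number of monomials $z_iz^\alpha$ with $z^\alpha\in\mathcal A$ is least when $\mathcal A$ is a lexicographic segment. After dividing by a power of $z_0$, such a segment has degree $x'\le x$. Give the pair $(z^\alpha,z_i)$ the weight $\alpha_i+1$. The total weight is $(x'+v+1)|\mathcal A|$, and each product receives weight at most $x'+1$.

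(ii) Near a general point, choose a frame of the subsheaf from $W$, and expand the elements of $W$ as vectors of power series. Order terms first by a monomial order and then by position, and take lowest terms. Let $\mathcal A_i\subset\mathbb Z^v$ be the set of exponents so obtained in position $i$. These sets are nonempty and $\sum|\mathcal A_i|=\dim W$. If $s_i$ has lowest term $z^{\alpha_i}$ in position $i$, then $s_1\wedge\dots\wedge s_{c'}$ has lowest exponent $\sum\alpha_i$. In an ordered group, $|\mathcal A_1+\dots+\mathcal A_{c'}|\ge\sum|\mathcal A_i|-c'+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $k=j-2c+1$ and $\Theta=u_0+\dots+u_{j+1-d}$. The $u_i$ increase with $i$, so Proposition~\ref{main} gives
\begin{equation}\label{A}
w_j\ge h_Y(j)-\Theta,\qquad \Theta\le(d-j)u_0 .
\end{equation}

If $s\in H^0(E(1))$ and $dF(s)=hP$ with $P\in S_d$, then $s-h\psi(P)$ is a section of $N(1)$. Hence $U_1=H^0(Y,N(1))|_{Y'}$. Let $W$ be the image of $\bigwedge^cU_1$ in $H^0(Y',(\det N)(c))$. The elements of $S_iW$ extend to sections of $(\det N)(c+i)$ on $Y$. Therefore
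\[
h^0((\det N)(c+i))-h^0((\det N)(c+i-1))\ge\dim S_iW .
\]
Summing, and using \eqref{det}, we get
\begin{equation}\label{B}
w_j\ge\sum_{i=0}^{k-1}\dim S_iW .
\end{equation}

Let $c'\ge2$ be the generic rank of $U_0$ (Lemma~\ref{rank}), and let $W_0$ be the image of $\bigwedge^{c'}U_0$. We have $S_1U_0\subset U_1$, and $U_1$ generates $N(1)|_{Y'}$. Wedging with $c-c'$ suitable elements of $U_1$ thus embeds $S_{c'}W_0$ in $W$. By Lemma~\ref{grow},
\begin{equation}\label{C}
\dim S_{c'-2}W_0\ge u_0-1,\qquad \dim W\ge u_0+1 .
\end{equation}
So $w_j>ku_0$, and together with \eqref{A} this proves (i).

For (ii), put $T=\binom{j+m+1}{m+1}$ and suppose that $w_j\le T$. A general $\PP^{c+2}$ defined over $\QQ$ cuts $X$ in a generic hypersurface of dimension $c+1$ and degree $d>2(c+1)$, and cuts $f(Y)$ in an integral curve. If this curve is planar, it has degree $d$ by Proposition~\ref{low}, and $f(Y)$ is a section of $X$ by a $\PP^{m+1}$. So it is not planar, and its degree is at least $2d-4>2j+1$. Its general hyperplane section then has Hilbert function at least $2i+1$ in each degree $i\le j$. Summing $m$ times gives $h_Y(j)\ge T+\binom{j+m}{m+1}$. By \eqref{A},
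\begin{equation}\label{D}
\Theta\ge\binom{j+m}{m+1}=\frac T\rho\ge\frac{w_j}\rho,\qquad\text{where }\ \rho=1+\frac{m+1}j .
\end{equation}
We shall contradict this by showing that $w_j>\rho\Theta$.

Call $x$ \emph{admissible} if $\binom{x+v}v\ge T$, and let $\theta=1+v/(x+1)$. The spaces $U_{-i}$ $(i\ge0)$, $S_iW_0$ $(i\le c')$ and $S_iW$ $(i<k)$ have dimension at most $w_j\le T$. So for admissible $x$, Lemma~\ref{grow} and \eqref{C} give
\begin{equation}\label{Eq}
u_{-i}\le\theta^{-i}u_0,\qquad \dim S_iW\ge\theta^i\dim W\ \ (i<k),\qquad \dim W\ge\theta^2(u_0-1).
\end{equation}
The values of $x$ used below are shown to be admissible in part~3 of the Appendix.

\emph{Case} (a). Here $k\ge m+4$, $j\ge m+7$, and $\Theta$ has $m+2$ terms. If $2j\ge(m+1)(m+2)$, then $w_j/\Theta>(m+4)/(m+2)\ge\rho$. Otherwise $m\ge4$, and we take $x=vj-1$, so that $\theta=1+1/j$. Then
\[
w_j\ge u_0(1+\theta+\dots+\theta^{m+1})\ge\theta^{m+1}\Theta>\rho\Theta .
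\]

\emph{Case} (b). Here $v\ge4c+2\ge10$ and $j\ge4$. If $j=d-m-2>5m$, then $k>4m$ and $w_j/\Theta>4m/(m+2)>2>\rho$. So assume $j\le5m$. Take $x=j+1$ if $v\ge2j+2$, and $x=2j-1$ otherwise. By \eqref{Eq}, $\Theta\le u_0\theta/(\theta-1)\le12u_0$. By \eqref{D}, $\Theta\ge\binom{15}{12}=455$, so $u_0\ge38$. Now \eqref{B} and \eqref{Eq} give
\[
w_j/\Theta>0.97\,\theta(\theta^k-1).
\]
If $v\ge2j+2$, then $\theta-1=v/(j+2)\ge5/3$ and $\rho\le3\theta/2$, so the right side exceeds $\rho$. If $v\le2j+1$, then $j\ge5$ and $\rho\le18/5$. Moreover $k\ge j-v/2+2$, whence $k\ge2$ and
\[
\theta=1+\frac v{2j}\ge1+\frac v{v+2k-4}\ge1+\frac5{k+3}.
\]
Thus $\theta(\theta^k-1)\ge6$ for $k=2$, and $\theta^k\ge(11/6)^3>6$ for $k\ge3$. Again the right side exceeds $\rho$.
\end{proof}

\section*{Appendix}

We verify the numerical assertions used above. In parts 1 and 2 we have $d\ge6$ and $2\le a\le n\le d/2$. The function $\pi$ is convex in $e$ and convex in $a$.

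\medskip
\noindent\textbf{1. The range $a+1\le e\le2d-5$.} Use \eqref{cast} and $a^2+2a\ge6a-4$. According as $\ell=e-g+1$ or $\ell\le e/2+1$, the difference $h_Y(d)-D$ is at least
\[
\Phi_1=(d-a-2)e-\pi-\frac{(a+2)d}2+5a-1\qquad\text{or}\qquad \Phi_2=\Phi_1+\frac{(a-1)e}2-\pi .
\]
Both are concave in $e$ and concave in $a$. So it suffices to check positivity at $e=a+1$, and at $e=2d-5$ with $a=2$ or $a=d/2$.
\begin{itemize}
\item At $e=a+1$ we have $\Phi_2>\Phi_1=a(d/2-a)+15a/8-3>0$.
\item At $e=2d-5$, $a=2$, we have $\Phi_1=(d-4)^2+3/4$ and $\Phi_2=2$.
\item At $e=2d-5$, $a=d/2$, we have $\pi\le49d/16-15$. Hence
\[
\Phi_1\ge\tfrac34d^2-\tfrac{129}{16}d+24>0,\qquad \Phi_2-\Phi_1\ge\tfrac12d^2-\tfrac{85}{16}d+\tfrac{35}2>0 .
\]
\end{itemize}

\medskip
\noindent\textbf{2. The range $2d-4\le e\le e_1$, with $d\ge7$ and $g\le g_0$.} By Proposition~\ref{slope} we have $e\le2g$, except possibly when $(n,d)=(4,8)$.

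In that exceptional case $\ell=e-g+1$ and $g-1\ge e/4$. For $a=2,3,4$ this gives $D\le4e+8$, $19e/4+5$, $11e/2$ respectively. The concave functions $H_a$ take the values $78,82,87$ at $e=12$, and $107,115,135$ at $e=23$. So $H_a(e)>D$.

Now let $e\le2g$. From $\ell\le e/2+1$, $g\le g_0$ and $n\le d/2$ we get
\[
D\le D_a(e):=\frac{(a+5)e}2+\frac{d^2+(a-4)d}2-a^2-a+2 .
\]
For $a=2,3$ it suffices, by concavity, to check $H_a>D_a$ at $e=2d-4$ and at one value $e\ge e_1$. We have $H_2\ge de-(e-3/2)^2/6$ and $H_3\ge de+1-(e-5/2)^2/6$. At $e=2d-4$ these give
\[
6(H_2-D_2)\ge5d^2-38d+77>0,\qquad 6(H_3-D_3)\ge5d^2-43d+119>0 .
\]
At the other end the values are as follows.
\[
\begin{array}{c|c|c|c}
d& e& H_2-D_2& H_3-D_3\\ \hline
7&16&15/2&8\\
8&23&13/2&5\\
\ge9&(d^2+3d+10)/4&(d^2-d-38)/8&1
\end{array}
\]

For $a\ge4$ we have $d\ge8$ and
\[
H_a(e)-D_a(e)\ge\Phi(a,e):=de+19-\pi-\frac{(a+5)e}2-\frac{d^2+(a-4)d}2 ,
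\]
which is concave in each variable. We have $\Phi(4,2d-4)=d^2-\frac{19}2d+\frac{247}8>0$. For $d=8,9$ only $a=4$ occurs, and $\Phi(4,e_1)>17$. For $d\ge10$ the remaining corners give
\begin{align*}
\Phi(4,\,4d+3)&=\tfrac32d^2-15d+\tfrac{11}2>0,\\
\Phi(d/2,\,2d-4)&\ge\tfrac34d^2-10d+44>0,\\
\Phi(d/2,\,4d+3)&\ge\tfrac94d^2-20d-4>0 .
\end{align*}

\medskip
\noindent\textbf{3. Admissible values of $x$.} Recall that $T=\binom{j+v+2}{v+2}$.

In case (a), $x=vj-1$, $v\ge3$ and $v+8\le j<(v+2)(v+3)/2$. For $v=3$ and $j=11,\dots,14$, the numbers $\binom{x+3}3$ are $6545$, $8436$, $10660$, $13244$, and the values of $T$ are $4368$, $6188$, $8568$, $11628$. For $v\ge4$ we have
\[
\binom{x+v}v\ge\frac{(vj)^v}{v!},\qquad T\le\frac{(3j/2)^{v+2}}{(v+2)!}.
\]
So it suffices that $(2v/3)^v(v+1)\ge\frac9{16}(v+2)(v+3)^2$. This holds for $v=4$. When $v$ increases by $1$, the left side more than doubles and the right side less than doubles.

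In case (b), divide both sides by $\binom{j+v}v$. We need
\[
\prod_{i=j+1}^x\Bigl(1+\frac vi\Bigr)\ \ge\ \Bigl(1+\frac j{v+1}\Bigr)\Bigl(1+\frac j{v+2}\Bigr).
\]
If $v\ge2j+2$ and $x=j+1$, the left side is at least $3$ and the right side is less than $9/4$. If $x=2j-1$, with $5\le j\le5m$ and $v\ge10$, the left side is at least $(1+5/j)^{j-1}$. This increases with $j$; it is $16$ at $j=5$ and exceeds $36$ at $j=30$. The right side is at most $16$ if $j\le3v$, and at most $36$ in any case.

\end{document}
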